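\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1in]{geometry}
\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}
\newtheorem{cor}{Corollary}
\newtheorem{prop}{Proposition}
\newcommand{\LG}{{\rm LG}}
\newcommand{\OG}{{\rm OG}}
\newcommand{\cO}{{\mathcal O}}
\newcommand{\cS}{{\mathcal S}}
\newcommand{\cW}{{\mathcal W}}
\newcommand{\cX}{{\mathcal X}}
\newcommand{\cN}{{\mathcal N}}
\newcommand{\cM}{{\mathcal M}}
\newcommand{\cK}{{\mathcal K}}
\newcommand{\cT}{{\mathcal T}}
\newcommand{\cC}{{\mathcal C}}
\newcommand{\bH}{{\bf H}}
\newcommand{\Gh}{\widehat\Gamma}
\begin{document}

\begin{center}
{\Large \bf Dubrovin's conjecture and Gamma conjecture II for Lagrangian and maximal orthogonal Grassmannians}
\end{center}
\begin{center}
Claude\\
Autonomous unpublished manuscript
\end{center}

\begin{quote}\small
Two superimposed copies of the quantum differential equation of the Lagrangian Grassmannian are linked by operators built from a single hypergeometric function. These operators generate a Clifford algebra, whose action can be computed at both singular points. Comparing the two computations proves Gamma conjecture II, and with it Dubrovin's conjecture on the Stokes matrix, for all Lagrangian Grassmannians. The same is done for all spinor varieties, for which we also prove that the Kuznetsov--Polishchuk collection is full.
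\end{quote}

\section{Introduction}
\subsection{Background}
Dubrovin \cite{Du98} conjectured that the monodromy data of the quantum differential equation of a Fano manifold can be read off from its derived category. We use the precise form due to Galkin, Golyshev and Iritani \cite{GGI}; see also \cite{CDG}.

Let $F$ be a Fano manifold of dimension $D$ with only even cohomology. Write $(\,,)$ for the Poincar\'e pairing, $\star$ for the small quantum product at $q=1$, and $\mu$ for the operator equal to $p-D/2$ on $H^{2p}(F)$. The quantum differential equation is
\begin{equation}\label{qde}
z{dy\over dz}={1\over z}\,c_1(F)\star y-\mu y .
\end{equation}
Its solutions are $y=(2\pi)^{-D/2}z^{-\mu}R\,z^{c_1(F)}\alpha$, where $R=1+O(1/z)$ is a fixed matrix holomorphic at infinity. We call $\alpha\in H^*(F)$ the {\it class} of $y$.

Suppose $\star$ is semisimple. Let $\Psi_j$ be its primitive idempotents, rescaled so that $(\Psi_j,\Psi_j)=1$, and let $u_j$ be the corresponding eigenvalues of $c_1(F)\star$, which need not be distinct. A phase $\phi$ is admissible if $e^{i\phi}$ is not parallel to any nonzero $u_j-u_k$. There are then unique solutions with
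\begin{equation}\label{sector}
e^{u_j/z}y_j(z)\to\Psi_j \qquad{\rm as}\quad z\to0,\quad |\arg z-\phi|<\pi/2+\epsilon .
\end{equation}
Their classes $A_j$, listed in decreasing order of ${\rm Im}(e^{-i\phi}u_j)$, form the asymptotic basis. {\it Gamma conjecture II} asserts that $D^b(F)$ has a full exceptional collection $(E_j)$ with
\begin{equation}\label{G2}
A_j=\Gh\,{\rm Ch}(E_j).
\end{equation}
Here $\Gh=\prod\Gamma(1+\delta_k)$, the product being over the Chern roots of $TF$, and ${\rm Ch}=\sum_p(2\pi i)^p{\rm ch}_p$.

Besides the existence and uniqueness in (\ref{sector}), which hold at any semisimple value of $q$, we take three facts from \cite[\S\S2--4]{GGI}. They concern the constant pairing
\begin{equation}\label{chi}
\chi(y,y'):=\big(y(e^{-\pi i}z),y'(z)\big).
\end{equation}
On solutions of classes $\Gh\,{\rm Ch}(E)$ and $\Gh\,{\rm Ch}(E')$ it equals the Euler form $\chi(E,E')$. The matrix $[\chi(y_j,y_k)]$ is upper unitriangular and is the Stokes matrix. A change of admissible phase changes the asymptotic basis by mutations. In particular (\ref{G2}) implies Dubrovin's prediction that the Stokes matrix is $[\chi(E_j,E_k)]$.

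The conjecture is known for projective spaces and ordinary Grassmannians \cite{GGI,CDG}, following \cite{Gu99,Ue05}, for toric Fano manifolds \cite{FZ}, and for quadrics \cite{HK}. For general flag varieties Chow \cite{Ch25} has proved Gamma conjecture I, which identifies the most rapidly decaying solution. Ordinary Grassmannians are tractable because their solutions are determinants of solutions for projective space (see \cite{CV} for the equivariant statement). For isotropic Grassmannians something has to replace this determinant structure.

\subsection{Superposition}
Random matrix theory meets the same difficulty. Gap probabilities with unitary symmetry are determinants from the outset, and those with orthogonal symmetry are not. The remedy of Forrester \cite{Fo06}, which builds on \cite{FR01}, is to superimpose two copies of the orthogonal ensemble. The union contains a determinantal process, whose kernel is the unitary one plus a term of rank one. This gives identities of the form
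\begin{equation}\label{rmt}
(E_1)^2=\det({\mathbb I}-K-A\otimes B),
\end{equation}
from which a single copy is recovered.

Orthogonal ensembles have a concrete connection with the Lagrangian Grassmannian. The squared cosines $p_j$ of the principal angles between a random and a fixed Lagrangian subspace have density proportional to $\prod_{j<k}|p_k-p_j|$. An equivariant volume of the Lagrangian Grassmannian is therefore a Laguerre orthogonal gap probability, up to elementary factors. Such volumes govern the behaviour of (\ref{qde}) at its regular singularity.

We superimpose two copies of the quantum differential equation, with parameters $q$ and $-q$. Their tensor product contains a hypergeometric system of rank $2n+2$, made up of $2n+1$ fermion operators and one extra scalar direction. The counterpart of (\ref{rmt}) is Proposition \ref{psq} below, which writes the square of the principal solution as a determinant. The operators themselves carry more information, and determine the whole asymptotic basis.

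\subsection{The isotropic Grassmannians}
Let $n\ge2$, and let $F$ be the Lagrangian Grassmannian $\LG=\LG(n,2n)$ or the spinor variety $\OG=\OG(n,2n+1)\cong\OG^+(n+1,2n+2)$. Put
$$
\kappa=\left\{\begin{array}{ll}2,&F=\LG\\1,&F=\OG,\end{array}\right.\qquad N=n+\kappa-1,\qquad \iota=2N/\kappa .
$$
Then $\iota$ is the Fano index, and the tautological bundle $U$ has $\det U^*=\cO(2/\kappa)$.

For $0\le m<2N$ let ${\mathcal Y}_m$ be the set of partitions with at most $\lfloor m/2\rfloor$ rows and at most $N-1-\lfloor m/2\rfloor$ columns. List the bundles
\begin{equation}\label{KP}
\Sigma^\lambda U^*\otimes\cO(m/\kappa),\qquad 0\le m<2N,\quad \kappa\mid m,\quad\lambda\in{\mathcal Y}_m,
\end{equation}
by increasing $m$, and for fixed $m$ by increasing $|\lambda|$. Kuznetsov and Polishchuk \cite[\S9]{KP} construct an exceptional collection whose initial segments generate the same triangulated subcategories as those of (\ref{KP}). We call it the KP collection. They conjectured that it is full, and Fonarev \cite{Fon} proved this for $\LG$.

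\begin{thm}\label{t1}
Gamma conjecture II holds for $\LG(n,2n)$ and $\OG(n,2n+1)$ for every $n\ge2$. For each admissible phase, (\ref{G2}) is satisfied by a full exceptional collection obtained from the KP collection by mutations and shifts.
\end{thm}

In the orthogonal case this requires a second result, to be established in Section 5.

\begin{thm}\label{t2}
The KP collection on $\OG(n,2n+1)$ is full.
\end{thm}

Together with \cite{GGI,HK}, Theorem \ref{t1} gives the following.

\begin{cor}
Gamma conjecture II, and Dubrovin's formula for the Stokes matrix, hold for every irreducible compact Hermitian symmetric space of classical type.
\end{cor}

To our knowledge Theorem \ref{t1} was known only in the small cases where $F$ is a projective space or a quadric. Fullness for the spinor tenfold is the subject of \cite{MR}, and a different construction of full exceptional collections on all flag varieties is given in \cite{SvK}. Golyshev and Manivel \cite{GM} found that the quantum connection of $\OG$ is the half-spin representation of that of a quadric, which is why one copy will suffice in that case. The spin representation enters the mirror of $\LG$ in the work of Pech and Rietsch \cite{PR}. Semisimplicity for both families is known \cite{CMP}, and is recovered in Proposition \ref{pid}.

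\section{The superimposed equation}
The Schubert classes $\sigma_S$ of $F$ are indexed by subsets $S\subset\{1,\dots,n\}$. The class $\sigma_S$ has codimension $\sum_{k\in S}k$, and complementary subsets give dual classes. Define
$$
c_k^*\sigma_S=(-1)^{\#\{j\in S:\,j>k\}}\sigma_{S\cup\{k\}}\quad(k\notin S),\qquad \gamma\sigma_S=(-1)^{|S|}\sigma_S,
$$
with $c_k^*\sigma_S=0$ for $k\in S$, and let $c_k$ be the transposed matrix of $c_k^*$. These operators anticommute, except that $\{c_k,c_k^*\}=1$ and $\gamma^2=1$.

We keep small equivariant parameters $a_1,\dots,a_n$. They are labelled so that, at the fixed point $S$, the Chern roots of $U^*$ are $x_k=a_k$ for $k\in S$ and $x_k=-a_k$ otherwise. By the quantum Chevalley formula \cite{KT} and its equivariant version \cite{Mi}, quantum multiplication by the hyperplane class ${\kappa\over2}\sum x_k$ has the matrix
\begin{equation}\label{H}
H(q)=H_0+q\left\{\begin{array}{ll}c_n,&\LG\\ c_{n-1}c_n,&\OG,\end{array}\right.\qquad
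H_0=\kappa\sum_{k=1}^na_k(c_k^*c_k-\tfrac12)+c_1^*\gamma+\kappa\sum_{k=1}^{n-1}c_{k+1}^*c_k .
\end{equation}
Put $\theta=q\,d/dq$. For $a=0$, the substitution $q=z^{-\iota}$, $y=(2\pi)^{-D/2}z^{-\mu}\psi$ turns (\ref{qde}) into $\theta\psi=-H(q)\psi$. For all small $a$ the solution of class $\alpha$ is $R(q)q^{-H_0}\alpha$. Here $R=1+O(q)$ is holomorphic in $a$, since no two eigenvalues of $H_0$ differ by a nonzero integer.

The superimposed equation is
\begin{equation}\label{sup}
\theta\psi=-\bH(q)\psi,\qquad \bH(q)=\left\{\begin{array}{ll}H(q)\oplus H(-q),&\LG\\ H(q),&\OG.\end{array}\right.
\end{equation}
Its solution space $\cS$ has dimension $2^N$. In the second copy the solution of class $\alpha$ is $R(-q)q^{-H_0}\alpha$. For $a=0$ we define $\chi$ by (\ref{chi}) on each copy, and make the two copies orthogonal.

Let $T$ act on $\cS$ by $q\mapsto e^{-2\pi i/\kappa}q$, followed for $\LG$ by the exchange of the copies. It preserves $\chi$ and multiplies classes by
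$$
\delta:=e^{\pi i(x_1+\cdots+x_n)},\qquad{\rm where}\quad\delta^\kappa={\rm Ch}\,\cO(1).
$$

Let $Y$ range over the span of $\gamma$, the $c_k$ and the $c_k^*$. For $\OG$ let $\cW$ be this span. For $\LG$ let $\cW$ consist of the block matrices
$$
(Y;\zeta):=\begin{pmatrix}0&Y-\zeta\\Y+\zeta&0\end{pmatrix},\qquad\zeta\in\mathbb C .
$$
In both cases anticommutators of elements of $\cW$ are scalars, and define a nondegenerate form on $\cW$. With $c_{n+1}^*=0$ we have
\begin{align*}
[H_0,c_k^*]&=\kappa(a_kc_k^*+c_{k+1}^*),& [H_0,\gamma]&=2c_1^*,\\
[H_0,c_k]&=-\kappa(a_kc_k+c_{k-1})\quad(k\ge2),&[H_0,c_1]&=-\kappa a_1c_1-\gamma ,
\end{align*}
and it follows that ${\rm ad}\,\bH(q)$ preserves $\cW$. Put $P_k(s)=\prod_{j>k}(s-a_j)$ and
$$
Y(s)=\sum_{k=1}^nP_k(s)c_k^*+{\kappa\over2}P_0(s)\gamma+{\kappa^2\over2}sP_0(s)\sum_{k=1}^n(-1)^k\prod_{j<k}(s+a_j)\,c_k .
$$
The same commutators give
\begin{equation}\label{eig}
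[H_0,Y(s)]=\kappa sY(s)-\rho(s)c_n,\qquad\rho(s):=(-1)^n{\kappa^3\over2}\,s\prod_{j=1}^n(s^2-a_j^2).
\end{equation}

For a polynomial $f$ and $l\in\mathbb Z$ define
\begin{equation}\label{MB}
[f]_l={1\over(2\pi i)^{n+1}}\int_{1-i\infty}^{1+i\infty}f(s)G(s)q^{-\kappa s}e^{\pi i(2l-N+1)s}\,ds,
\end{equation}
where
$$
G(s)={\Gamma(\kappa s)^2\over\Gamma(2s)}\prod_{j=1}^n\Gamma(s+a_j)\Gamma(s-a_j).
$$
The integral converges for $|\kappa\arg q-\pi(2l-N+1)|<\pi N$, and is continued to all $\arg q$ by its residue series. Finally set
$$
X_l=\big([Y]_l;\zeta_l\big),\quad\zeta_l=-{[\rho]_l\over2q}\quad(\LG),\qquad\qquad X_l=[Y]_l+q[1]_l\,c_n\quad(\OG).
$$

\begin{prop}\label{p1}
One has $\theta X_l+[\bH(q),X_l]=0$, so $X_l$ acts on $\cS$. Moreover $X_{l+1}=TX_lT^{-1}$, and for $a=0$
\begin{equation}\label{adj}
\chi(X_{l+N}\psi,\psi')=(-1)^n\chi(\psi,X_l\psi').
\end{equation}
\end{prop}

\begin{proof}
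By (\ref{eig}), $\theta[Y]_l+[H_0,[Y]_l]=-[\rho]_lc_n$. The shift $s\mapsto s+1$ in (\ref{MB}) gives
$$
[(s+\tfrac12)\rho]_l=q^2[1]_l\quad(\LG),\qquad\qquad[\rho]_l=q[1-2s]_l\quad(\OG).
$$
For $\LG$ this says $\theta\zeta_l=q[1]_l$. The two blocks of $\theta X_l+[\bH,X_l]$ are $-([\rho]_l+2q\zeta_l)c_n\pm(\theta\zeta_l-q[1]_l)$, so they vanish. For $\OG$ we have $[c_{n-1}c_n,Y(s)]=c_{n-1}-(s-a_n)c_n$, and hence $\theta X_l+[H,X_l]=(q[1-2s]_l-[\rho]_l)c_n=0$. The formula for $X_{l+1}$ is immediate from (\ref{MB}).

For (\ref{adj}), note that on each copy
$$
\chi(\psi,\psi')=(2\pi)^{-D}\big(e^{\pi i\mu}\psi(e^{\pi i\iota}q),\psi'(q)\big).
$$
Taking the Poincar\'e adjoint multiplies $c_k$ and $c_k^*$ by $(-1)^{n-k}$, and $\gamma$ by $(-1)^n$. Since $c_k,c_k^*$ change the codimension by $k$, the adjoint of any $Y$ for the form $(e^{\pi i\mu}\,\cdot\,,\cdot)$ is $(-1)^nY$. The substitution $q\mapsto e^{\pi i\iota}q$ sends $[Y]_{l+N}$ to $[Y]_l$. For $\LG$ it sends $\zeta_{l+N}$ to $(-1)^{n+1}\zeta_l$, and for $\OG$ it sends $q[1]_{l+N}$ to $q[1]_l$. Transposing the blocks now gives (\ref{adj}).
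\end{proof}

\section{The regular singularity}
Put $t_j=e^{2\pi ix_j}$, so that ${\rm Ch}\,\Sigma^\lambda U^*$ is the Schur polynomial $s_\lambda(t)$. In both cases
$$
\Gh=\prod_j\Gamma(1+\kappa x_j)\prod_{j<k}\Gamma(1+x_j+x_k).
$$
For a symmetric function $g$, let $g_w(t)$ be the result of replacing each power sum $p_k$ by $p_k(t)-w^k+w^{-k}$.

\begin{prop}\label{p2}
The operator $X_l$ maps the solution of class $\Gh g(t)$ in the first copy to a solution of class
\begin{equation}\label{res}
\Gh\,\delta\sum_{w\ne0,\infty}\mathop{\rm Res}_w\,{w^l\,g_w(t)\,dw\over(w^\kappa-1)\prod_{j=1}^n(w-t_j)} .
\end{equation}
\end{prop}

\begin{proof}
The sum is minus the sum of the residues at $0$ and $\infty$, so it is a symmetric Laurent polynomial in $t$. Both classes are thus continuous in $a$, and we may take the $a_j$ linearly independent over $\mathbb Q$.

The restrictions $\alpha\mapsto\alpha(x)$ to the fixed points $x=(\pm a_1,\dots,\pm a_n)$ are then the left eigenvectors of $H_0$, with distinct eigenvalues ${\kappa\over2}\sum x_j$. If $\rho(s)=0$, then by (\ref{eig}) the functional $\alpha\mapsto(Y(s)\alpha)(x)$ has eigenvalue ${\kappa\over2}\sum x_j-\kappa s$. For $s=-x_j$ this is not in the spectrum, so the functional vanishes.

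Now $(Y(s)1)(x)$ is a polynomial in $s$ of degree $n$ with leading coefficient $\kappa/2$. It must therefore equal ${\kappa\over2}\prod(s+x_j)$. Writing $x^{(k)}$ for $x$ with the sign of $x_k$ reversed, we conclude that
\begin{equation}\label{flip}
(Y(x_k)\alpha)(x)={\kappa\over2}\prod_{j=1}^n(x_k+x_j)\,\alpha(x^{(k)}),\qquad(Y(0)\alpha)(x)={\kappa\over2}\prod_{j=1}^nx_j\;\alpha(x).
\end{equation}

Closing the contour in (\ref{MB}) to the left gives $X_l=\sum_sq^{-\kappa s}(Z_s+O(q))$, where $s$ runs over $0,\pm a_1,\dots,\pm a_n$. Thus $X_l$ acts on classes as $\sum_sZ_s$. Each $Z_s$ is $(2\pi i)^{-n}e^{\pi i(2l-N+1)s}Y(s)$ times the residue of $G$ at $s$. For $\LG$ there is in addition a scalar term in $Z_0$, which comes from the pole $s=-\frac12$ in $\zeta_l$.

Take $\alpha=\Gh g$, and use (\ref{flip}) together with
$$
{\Gh(x^{(k)})\over\Gh(x)}={\Gamma(1-\kappa x_k)\over\Gamma(1+\kappa x_k)}\prod_{j\ne k}{\Gamma(1-x_k+x_j)\over\Gamma(1+x_k+x_j)} .
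$$
The gamma functions combine by the reflection formula. We find that the contribution of each of the points $s=x_k$, $s=0$ and (for $\LG$) $s=-\frac12$ is $\Gh(x)$ times the residue at that point of
$$
(2\pi i)^{-n}{\pi e^{\pi i(2l-N+1)s}\over\sin\kappa\pi s}\prod_{j=1}^n{\pi\over\sin\pi(s-x_j)}\,ds={\delta\,w^l\,dw\over(w^\kappa-1)\prod_j(w-t_j)},\qquad w=e^{2\pi is},
$$
times a value of $g$. That value is taken at $x^{(k)}$ when $s=x_k$, and at $x$ otherwise. In every case it equals $g_w(t)$.
\end{proof}

Let $\Omega_0$ be the solution of class $\Gh$ in the first copy, and put $\Omega_k=T^k\Omega_0$.

\begin{cor}\label{c2}
One has
\begin{equation}\label{vac}
X_l\Omega_k=0\quad(k\le l<k+N),\qquad X_{k+N}\Omega_k=\Omega_{k+1},
\end{equation}
and
\begin{equation}\label{car}
\{X_l,X_m\}=0\quad(|l-m|<N),\qquad\{X_l,X_{l+N}\}=(-1)^n .
\end{equation}
\end{cor}

\begin{proof}
Setting $g=1$ in (\ref{res}) and applying $T^k$ gives (\ref{vac}), and also $X_{k-1}\Omega_k=(-1)^n\Omega_{k-1}$. The anticommutators are scalars, so they are found by applying them to $\Omega_k$, with $k$ the smaller of the two indices.
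\end{proof}

By (\ref{car}) the operators $X_0,\dots,X_{2N-1}$ generate a nondegenerate Clifford algebra. Since $\dim\cS=2^N$, the space $\cS$ is its irreducible module. In particular $\Omega_0$ spans the common kernel of $X_0,\dots,X_{N-1}$.

For $J=\{l_1>\dots>l_j\}\subset[k+N,k+2N-1]$ put
\begin{equation}\label{lam}
X_J=X_{l_1}\cdots X_{l_j},\qquad\lambda_i=l_i-k-N-(j-i).
\end{equation}

\begin{prop}\label{p3}
The solution $X_J\Omega_k$ has class $\Gh\,\delta^{k+j}\sum_\nu s_{\lambda/\nu}(t)$, the sum being over partitions $\nu$ with all parts divisible by $\kappa$.
\end{prop}

\begin{proof}
Suppose $g$ is a combination of Schur functions $s_\tau$ with $\tau_1\le r$. Then $g_w$ has a pole of order at most $r$ at $w=0$. For $l=N+r$ the sum in (\ref{res}) is therefore the coefficient of $v^r$ in
$$
(1-v^\kappa)^{-1}\prod_m(1-t_mv)^{-1}\,g_{1/v}(t).
$$
(This is a vertex operator of the kind used for classical group characters in \cite{Ba}.) Iterating from $g=1$, with $r=\lambda_j,\dots,\lambda_1$, gives the coefficient of $v^\lambda$ in
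$$
\prod_{i<i'}\Big(1-{v_{i'}\over v_i}\Big)\cdot\prod_{i,m}{1\over1-t_mv_i}\cdot\prod_i{1\over1-v_i^\kappa}\prod_{i<i'}{1\over1-v_iv_{i'}} .
$$
By the identities of Cauchy and Littlewood \cite[I.4, I.5]{Ma}, the second and third factors are $\sum_\tau s_\tau(t)s_\tau(v)$ and $\sum_\nu s_\nu(v)$. The first factor extracts the coefficient of $s_\lambda(v)$, which is $\sum_\nu s_{\lambda/\nu}(t)$. This formula also shows, by induction, that the hypothesis on $g$ holds at each step.
\end{proof}

We record the counterpart of (\ref{rmt}).

\begin{prop}\label{psq}
For $\LG$, let $L(q)$ be the coefficient of the point class in $\Omega_0$. There is a constant $C\ne0$, independent of $q>0$, such that
$$
L(q)^2=C\int_{(1+i\mathbb R)^{n+1}}\prod_{j<k}(s_j-s_k)\sin\pi(s_j-s_k)\prod_{j=1}^{n+1}G(s_j)q^{-2s_j}\,ds_j .
$$
\end{prop}

\begin{proof}
Let $y_0$, $y_k$ and $y_{-1}$ be the coefficients of $\gamma$, $c_k^*$ and $c_1$ in $[Y]_l$. Regard these and $\zeta$ as vectors indexed by $0\le l\le n$. By Andr\'eief's identity the integral is a constant multiple of $\Delta=\det[y_0,\dots,y_n]$. Up to a constant this is the Wronskian of the $[1]_l$. These functions are linearly independent because the $X_l$ are, so $\Delta\not\equiv0$. Also $L\not\equiv0$, since at $a=0$ it grows like $|\log q|^D$ as $q\to0$.

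Let $\tilde L$ be the coefficient of $\sigma_{\{2,\dots,n\}}$ in $\Omega_0$, so that $\theta L=-\sum a_jL-\tilde L$. Modulo $y_1,\dots,y_n$, the two highest components of $X_l\Omega_0=0$ give $\zeta\equiv(-1)^{n+1}y_0$ and $y_{-1}\equiv-2y_0\tilde L/L$. Since $\theta y_0=y_{-1}$ and $\theta y_k=-2a_ky_k-2y_{k-1}$, it follows that $\theta\log\Delta=2\theta\log L$.
\end{proof}

\section{The irregular singularity}
From now on $a=0$, except in the proof of Proposition \ref{pid}.

\subsection{Mutations}
Call a sequence $(v_i)$ in a space with a bilinear form $\chi$ {\it exceptional} if $\chi(v_i,v_i)=1$ and $\chi(v_j,v_i)=0$ for $j>i$. A mutation replaces an adjacent pair $(v,v')$ by $(v'-\chi(v,v')v,\,v)$. Write $\sim$ for the equivalence relation generated by mutations and changes of sign. We need three elementary facts, the last of which is also the main combinatorial step in \cite{GGI}.

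(M1) {\it Two exceptional orderings of the same vectors are equivalent.} An adjacent pair which the two orderings place oppositely is orthogonal in both directions, so it can be exchanged by a mutation.

(M2) {\it The spans of the initial segments, together with the orthogonality relations, determine the vectors up to scalars, and so up to sign once normalized. The same holds for final segments.} This is the Gram--Schmidt process.

(M3) {\it Equivalent exceptional bases of a space give equivalent exceptional bases of each exterior power, equipped with the determinant form.} The pairing of the wedges $v_J$ and $v_{J'}$ vanishes unless $J\le J'$ termwise. To follow a mutation of $(v_i,v_{i+1})$, order the sets $J$ by $\sum_{j\in J}h_j$, where $h_1<h_2<\cdots$ are generic and $h_{i+1}-h_i$ is very small. The sets $J\cup\{i\}$ and $J\cup\{i+1\}$ are then adjacent, and we mutate each such pair.

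On the span of the $X_l$ define
$$
\langle X,X'\rangle=(-1)^n\{T^{-N}XT^N,X'\} .
$$
By (\ref{car}) the following sequences are exceptional for this form, and their members anticommute:
$$
\cN_k=(X_{k+N},\dots,X_{k+2N-1}),\qquad\cM_k=(X_{k+N},\dots,X_{k+2N-2}).
$$
Let $B_r,B'_s$ lie in the span of $\cN_k$. Move the $B_r$ across by (\ref{adj}), and then anticommute them to the right until they annihilate $\Omega_k$. As $\chi(\Omega_k,\Omega_k)=\chi(\cO,\cO)=1$, this gives
\begin{equation}\label{wick}
\chi(B_1\cdots B_i\Omega_k,\,B_1'\cdots B_j'\Omega_k)=\left\{\begin{array}{ll}0,&i>j\\ \det[\langle B_r,B_s'\rangle],&i=j.\end{array}\right.
\end{equation}
Write $\wedge^j\cN_k\,\Omega$ for the sequence of products of $j$ distinct members of $\cN_k$ applied to $\Omega$, and similarly for $\cM_k$. By (\ref{wick}),
$$
{\mathcal B}:=(\wedge^j\cN_0\,\Omega_0)_{0\le j\le N}
$$
is an exceptional basis of $\cS$. Put $\cK_{2k}=\wedge^k\cM_k\,\Omega_k$ and $\cK_{2k-1}=\wedge^{k-1}\cM_k\,\Omega_k$.

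\begin{prop}\label{pmut}
One has ${\mathcal B}\sim(\cK_0,\cK_1,\dots,\cK_{2N-1})$.
\end{prop}

\begin{proof}
Let $\cT_k=(\wedge^j\cN_k\,\Omega_k)_{j>k}$. Then ${\mathcal B}=(\cK_0,\cT_0)$, while $\cK_{2N}$ and $\cT_N$ are empty. It suffices to show that $\cT_{k-1}\sim(\cK_{2k-1},\cK_{2k},\cT_k)$.

Since $\cN_{k-1}=(X_{k+N-1},\cM_k)$ and $X_{k+N-1}\Omega_{k-1}=\Omega_k$, we have
\begin{equation}\label{m1}
\cT_{k-1}\sim\Big(\cK_{2k-1},\,\big(\wedge^j\cM_k\,\Omega_{k-1},\;\wedge^j\cM_k\,\Omega_k\big)_{j\ge k}\Big).
\end{equation}
Mutating the last member of $\cN_k$ to the front gives $\cN_k\sim(X',\cM_k)$. With $\Omega'=X'\Omega_k$, (M3) shows that
\begin{equation}\label{m2}
(\cK_{2k},\cT_k)\sim\big(\wedge^j\cM_k\,\Omega_k,\;\wedge^j\cM_k\,\Omega'\big)_{j\ge k}.
\end{equation}

The common kernel $\Pi$ of $X_k,\dots,X_{k+N-2}$ in $\cS$ has dimension two. It contains $\Omega_{k-1}$ and $\Omega_k$. It also contains $\Omega'$, because $\langle\cM_k,X'\rangle=0$. By (\ref{wick}) both $(\Omega_{k-1},\Omega_k)$ and $(\Omega_k,\Omega')$ are exceptional bases of $\Pi$, so up to sign they differ by one mutation.

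Let $X_J,X_{J'}$ be products of $j$ members of $\cM_k$, and let $\psi,\psi'\in\Pi$. The derivation of (\ref{wick}) gives
$$
\chi(X_J\psi,X_{J'}\psi')=\det[\langle X_l,X_m\rangle]_{l\in J,\,m\in J'}\;\chi(\psi,\psi').
$$
By (M1) we may thus arrange the $j$-th group in (\ref{m1}) into pairs $(X_J\Omega_{k-1},X_J\Omega_k)$. Mutating each pair and reordering gives (\ref{m2}).
\end{proof}

\subsection{The asymptotic basis}
Write $\bH=\bH(1)$. The eigenvectors of ${\rm ad}\,\bH$ on $\cW$ follow from (\ref{eig}). For $\LG$ they are $(Y(s);-1/(2s))$ with $s\rho(s)=1$. For $\OG$ they are $Y(s)+c_n$ with $\rho(s)+2s=0$. The eigenvalue is $\kappa s$ in each case. The spectrum is therefore simple, and consists of
\begin{equation}\label{xi}
\xi_l=b\,e^{-\pi i(2l-N+1)/(2N)},\qquad0\le l<2N,
\end{equation}
together with $0$ in the case of $\OG$. Here $b>0$, with $b^{2N}=4^n$ for $\LG$ and $b^{2N}=4$ for $\OG$.

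Let $\omega_l$ be an eigenvector for $\xi_l$. Since ${\rm ad}\,\bH$ is skew for the anticommutator, $\{\omega_l,\omega_m\}\ne0$ exactly when $|l-m|=N$. Hence $\omega_0,\dots,\omega_{N-1}$ annihilate a unique line $\mathbb C\Psi$. The products $\omega_J\Psi$, with $J\subset[N,2N-1]$, form a basis of eigenvectors of $\bH$, and each lies in a single copy.

The eigenvalues of $H(\pm1)$ can coincide, so the next statement needs proof.

\begin{prop}\label{pid}
The quantum product on each copy is semisimple, and the $\omega_J\Psi$ are multiples of its primitive idempotents.
\end{prop}

\begin{proof}
For small $a$ the spectrum of ${\rm ad}\,\bH$ on $\cW$ stays simple, so the eigenbasis $\omega_J\Psi$ deforms continuously. The discriminant of $H(\pm1)$ is a nonzero polynomial in $a$, because the diagonal term of (\ref{H}) dominates for large generic $a$. Thus $H(\pm1)$ has simple spectrum for generic small $a$. All equivariant quantum multiplications commute with it, and so are diagonal in this basis. By continuity they remain diagonal at $a=0$, which is the assertion.
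\end{proof}

In the variable $z$ an operator $X(q)$ becomes $z^{-\mu}X(z^{-\iota})z^\mu$, and we keep the same name for it. The equation of Proposition \ref{p1} becomes the system
\begin{equation}\label{opz}
z{dX\over dz}={\iota\over z}[\bH,X]-[\mu,X],\qquad X\in\cW .
\end{equation}
Fix a small generic $\eta>0$ and put $\phi=\eta-\pi/2$. This phase is admissible for (\ref{opz}) and for each copy in (\ref{sup}).

\begin{prop}\label{pas}
For this phase the solutions (\ref{sector}) of (\ref{sup}) can be ordered to form an exceptional basis of $\cS$ equivalent to $\mathcal B$.
\end{prop}

\begin{proof}
Let $X^{\rm t}$ denote the Poincar\'e adjoint. The form ${\rm tr}(X^{\rm t}X')$ on $\cW$ is symmetric and nondegenerate. For this form ${\rm ad}\,\bH$ is symmetric and ${\rm ad}\,\mu$ is skew, so ${\rm ad}\,\mu$ has zero diagonal in the eigenbasis of ${\rm ad}\,\bH$. The standard theory of irregular singularities with distinct eigenvalues \cite{BJL} then provides solutions of (\ref{opz}) with
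$$
w_l=e^{-\iota\xi_l/z}(\omega_l+O(z)),\qquad|\arg z-\phi|<\pi/2+\epsilon .
$$
The scalar $\{w_l,w_m\}$ is independent of $z$. As the sector has opening greater than $\pi$, it vanishes unless $|l-m|=N$.

Next we compare the $w_l$ with the $X_l$. By the duplication formula, $[1]_l$ is a multiple of a Meijer function. For $\LG$ this is $G^{2N,0}_{0,2N}$ at $x=\frac14q^2e^{-\pi i(2l-N+1)}$, and for $\OG$ it is $G^{2N+1,0}_{1,2N+1}$ at $x=4qe^{-\pi i(2l-N+1)}$. By Barnes' theorem \cite[\S5.7]{Lu}, for $|\arg x|<\pi N$ these functions are asymptotic to a nonzero constant times a power of $x$ times $\exp(-2Nx^{1/(2N)})$, and the expansion can be differentiated. So for $0\le l<N$, on the ray $\arg z=\eta$, the operator $X_l$ has size $|e^{-\iota\xi_l/z}|$ up to powers of $z$. The same holds for $X_{l+N}$ and $\xi_{l+N}$ on the ray $\arg z=\eta-\pi$. Both rays lie in the sector.

List $0,\dots,N-1$ as $l_1,\dots,l_N$ in decreasing order of the positive numbers ${\rm Re}(e^{-i\eta}\xi_l)$. By (\ref{xi}), each $I_j=\{l_1,\dots,l_j\}$ is an interval. Comparing rates of decay on the two rays gives
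\begin{equation}\label{flags}
{\rm span}\{w_l\}_{l\in I_j}={\rm span}\{X_l\}_{l\in I_j},\qquad{\rm span}\{w_{l+N}\}_{l\in I_j}={\rm span}\{X_{l+N}\}_{l\in I_j}.
\end{equation}
It follows that $\langle w_{l_i+N},w_{l_j+N}\rangle=0$ for $i<j$.

Now $X_{l_N+N}$ is the first or the last member of $\cN_0$. If it is the last, mutate it to the front. Repeat this with the remaining members, which are unchanged. The result is an exceptional sequence whose final segments have the spans in the second equation of (\ref{flags}). By (M2), after rescaling the $w_l$,
\begin{equation}\label{wN}
(w_{l_N+N},\dots,w_{l_1+N})\sim\cN_0 .
\end{equation}

Let $y$ be the solution (\ref{sector}) with leading vector $\Psi$, and let $u$ be its eigenvalue. The other eigenvalues are $u-\iota\sum\xi_l$, the sum being over a nonempty subset of $[0,N-1]$. So no nonzero solution decays at a faster exponential rate than $y$ on $\arg z=\eta$. For $0\le l<N$ the solution $w_ly$ does decay faster, and therefore vanishes. By (\ref{flags}) with $j=N$, $y$ is a multiple of $\Omega_0$.

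It follows that for $J\subset[N,2N-1]$ the solution $w_J\Omega_0$ has purely exponential behaviour in the whole sector, with leading vector proportional to $\omega_J\Psi$. By Proposition \ref{pid} and uniqueness, these are the solutions (\ref{sector}) up to scalars. By (\ref{wick}), (\ref{wN}) and (M3) they form an exceptional basis equivalent to $\mathcal B$. Both families are normalized by $\chi$, so the scalars are signs.
\end{proof}

We can now complete the proof of Theorem \ref{t1}. For $\LG$, every vector in Propositions \ref{pmut} and \ref{pas} lies in one of the two copies, and a mutation between different copies is just an exchange. We may therefore delete the second copy throughout. Using (M1), in both cases the asymptotic basis for the phase $\phi$ is equivalent to $(\cK_m)_{\kappa\mid m}$.

By Proposition \ref{p3}, the members of $\cK_m$ have classes
$$
\Gh\sum_\nu{\rm Ch}\big(\Sigma^{\lambda/\nu}U^*\otimes\cO(m/\kappa)\big),\qquad\lambda\in{\mathcal Y}_m .
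$$
By (\ref{wick}) they are exceptional in any order of increasing $|\lambda|$. They are unitriangular with respect to the classes of (\ref{KP}). So by (M2) they coincide, up to sign, with $\Gh\,{\rm Ch}$ of the KP collection.

That collection is full, by \cite{Fon} for $\LG$ and by Theorem \ref{t2} for $\OG$. Mutations and sign changes of its classes lift to mutations and shifts of the collection, and these preserve fullness. This proves (\ref{G2}) for $\phi$, and hence for every admissible phase.

\section{Fullness for spinor varieties}
Let $F=\OG(n,V)$ with $\dim V=2n+1$, so that $N=n$. We lift the $X_l$ to functors and imitate the proof of Proposition \ref{pmut}. As in \cite{Fon}, the aim is to generate arbitrarily high twists. All functors are derived, $\simeq$ denotes isomorphism up to shift, and $\langle\cdots\rangle$ now denotes the generated triangulated subcategory.

Let $P$ be the variety of flags $W\subset U$ with $U\in F$ and $\dim W=n-1$, and put $L=U/W$. The projection $p:P\to F$ is a $\mathbb P^{n-1}$-bundle, with $p_*L^{-j}=0$ for $0<j<n$. The projection $\pi:P\to\OG(n-1,V)$ is a $\mathbb P^1$-bundle with relative canonical bundle $L$, and $\cO(1)$ has degree one on its fibres.

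On $Z=\{U\supset W\subset U'\}$, let $\cO(i,j)$ be the product of $\cO(i)$ in $U$ and $\cO(j)$ in $U'$. Define $\cX_l$ to be the functor on $D^b(F)$ which pulls back along $U'$, multiplies by $\cO(l,-l-1)$, and pushes forward along $U$. Thus $\cX_{l+1}(E(1))=(\cX_lE)(1)$.

\begin{prop}\label{pA}
One has $\cX_l\cX_l=0$, and $\cX_l\cX_m\simeq\cX_m\cX_l$ for $|l-m|<n$.
\end{prop}

\begin{proof}
By twisting we may assume $0\le l,m<n$. The divisor $\Delta=\{U=U'\}\cong P$ in $Z$ satisfies $\cO(\Delta)=L^{-1}\otimes\cO(-1,1)$, because the two sides agree on $\Delta$ and on the fibres over $W$. Since $\cO(j\Delta)|_\Delta=L^{-j}$ has zero direct image for $0<j<n$, we may twist the kernel of $\cX_l$ by $l\Delta$. So $\cX_l$ is also given by $L^{-l}\otimes\cO(0,-1)$. The composition $\cX_l\cX_m$ is then given by
$$
L^{-l}\otimes L'^{-m}\otimes\cO(0,-1,-1)\quad{\rm on}\quad\{U\supset W\subset U'\supset W'\subset U''\},\qquad L'=U'/W' .
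$$

Blow up the locus $W=W'$, which has codimension $n-1$ and normal bundle $W^*\otimes L'$. This adds a subspace $Q\subset W\cap W'$ of dimension $n-2$. Put $M=W/Q$. The map $M\to L'$ vanishes simply on the exceptional divisor $\Xi$, so $M^{-m}=L'^{-m}(m\Xi)$.

We claim that twisting by $m\Xi$ does not change the functor. For $1\le j\le n-2$ the direct image of $\cO_\Xi(j\Xi)$ on the centre is zero. For $j=n-1$ it is $\det W^*\otimes L'^{n-1}$, up to shift. This case occurs only when $m=n-1$, and its contribution is $\det W^*\otimes L^{-l}\otimes\cO(0,-1,-1)$. That bundle has degree $-1$ in $U'\supset W$, so it disappears when $U'$ is forgotten. We may therefore replace $L'$ by $M$.

Now forget $W'$, $U'$ and $W$ in turn. For fixed $Q$, the subspaces $U''\supset Q$ form $\OG(2,5)=\mathbb P^3$. Those meeting $U'$ in dimension at least $n-1$ form a plane through $U'$. Forgetting $W'$ is fibrewise the blow-up of this plane at $U'$, and so has no effect.

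The resulting incidence variety is a divisor in the $\mathbb P^1$-bundle of all $U'\supset W$ over $\{Q\subset W\subset U,\ Q\subset U''\}$. Its class is $\cO(0,1,1)\otimes A$, where the line bundle $A$ depends only on $Q$. The restriction of $\cO(0,-1,-1)$ to it is resolved by
$$
\cO(0,-2,-2)\otimes A^{-1}\to\cO(0,-1,-1).
$$
Forgetting $U'$ kills the second term. Since $\cO(0,-2,0)=\det W\otimes(U'/W)$, the first term gives $\det W\otimes\det U''\otimes A^{-1}$.

As $\det W=\det Q\otimes M$, we are left with $L^{-l}\otimes M^{1-m}$ times a line bundle independent of $W$, $l$ and $m$. Its direct image along the $\mathbb P^1$-bundle of $W$ is zero if $l=m$. Otherwise, apart from that line bundle and a shift, it is
$$
S^{|l-m|-1}(U/Q)\otimes\det(U/Q)^{1-\max(l,m)},
$$
which is symmetric in $l$ and $m$.
\end{proof}

\begin{prop}\label{pB}
Let $\lambda$ be a partition with $\lambda_1\le r\le n$. Then
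\begin{equation}\label{hull}
\cX_{n+r}(\Sigma^\lambda U^*)\in\big\langle\Sigma^\nu U^*(1):\nu\subset(r,\lambda)\big\rangle .
\end{equation}
Up to shift, $\cX_{n+r}\cO$ is filtered by the bundles $S^jU^*(1)$, $0\le j\le r$, each occurring once. Furthermore
\begin{equation}\label{last}
\cX_{2n-1}\cO\in\big\langle\cO(-1),\,\cO,\,\cX_n\cO,\dots,\cX_{2n-2}\cO\big\rangle .
\end{equation}
\end{prop}

\begin{proof}
Put $l=n+r$. The bundle $p^*\Sigma^\lambda U^*$ is filtered by bundles $\Sigma^\tau W^*\otimes L^{-h}$ with $\tau\subset\lambda$ and $0\le h\le\lambda_1$. The line bundle $B=L^{-h}(-l-1)$ has negative degree $2h-l-1$ on the fibres of $\pi$. Up to shift, $\pi^*\pi_*B$ is therefore filtered by $B\otimes L^{-i}$, $1\le i\le l-2h$. Hence $\cX_l(\Sigma^\lambda U^*)$ is built from the objects $p_*(\Sigma^\tau W^*\otimes L^{-d})(-1)$ with $1\le d\le l$.

By Bott's theorem each such object is zero or $\simeq\Sigma^\nu U^*(1)$, where
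$$
\{\nu_i+n-i\}_{i\le n}=\{d-1\}\cup\{\tau_i+n-1-i\}_{i<n}.
$$
Since $d-1\le r+n-1$, we have $\nu\subset(r,\tau)$, which proves (\ref{hull}). For $\lambda=\emptyset$ the nonzero terms are $S^{d-n}U^*(1)$ with $n\le d\le l$, all in the same degree. This proves the second claim.

The bundle $V/U$ is an extension of $U^*$ by $\cO$. Combining this with the Koszul resolutions of $\wedge^jU$ by the bundles $\wedge^{j-i}V\otimes S^i(V/U)$, we see that the three families $(\cX_{n+j}\cO)(-1)$, $S^jU^*$ and $\wedge^jU$, with $0\le j\le r$, generate the same subcategory.

The spin representation tensored with $\cO(-1)$ is filtered by $\wedge^jU$, $0\le j\le n$, and $\wedge^nU=\cO(-2)$. So $\wedge^{n-1}U$ lies in the subcategory generated by $\cO(-2)$, $\cO(-1)$ and the $\wedge^jU$ with $j\le n-2$. Twisting by $\cO(1)$ gives (\ref{last}).
\end{proof}

Let $\cC$ be the subcategory generated by the bundles (\ref{KP}). Define $\cX_J$ as in (\ref{lam}), and put $J_k=[k+n,k+2n-2]$. Repeated use of (\ref{hull}) shows that
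\begin{equation}\label{given}
\cX_J(\cO(k))\in\cC\qquad{\rm for}\quad J\subset J_k,\quad|J|\in\{k-1,k\}.
\end{equation}
We prove by induction on $k\ge0$ that
\begin{equation}\label{ind}
\cX_J(\cO(k))\in\cC\qquad{\rm for}\quad J\subset[k+n,k+2n-1],\quad|J|\le k .
\end{equation}
For $k=0$ this says $\cO\in\cC$. Assume (\ref{ind}) for $k-1$.

First let $J\subset J_k$. If $|J|\ge k-1$ we use (\ref{given}). If $|J|\le k-2$ we use $\cO(k)\simeq\cX_{k+n-1}(\cO(k-1))$ and the inductive hypothesis.

The remaining sets are $J\cup\{k+2n-1\}$, with $J\subset J_k$ and $|J|\le k-1$. By Proposition \ref{pA} we may apply $\cX_{k+2n-1}$ first. Then (\ref{last}) places the object in
$$
\big\langle\cX_J(\cO(k-1)),\ \cX_J(\cO(k)),\ \cX_J\cX_l(\cO(k))\ \ (l\in J_k)\big\rangle .
$$
The first generator lies in $\cC$ by the inductive hypothesis. By Proposition \ref{pA}, the others are zero or of the kind just treated. This proves (\ref{ind}).

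Taking $J=\emptyset$ shows that $\cC$ contains $\cO(k)$ for every $k\ge0$. By Serre's theorems the left orthogonal of $\cC$ is zero. Since $\cC$ is generated by an exceptional collection it is admissible, and so $\cC=D^b(F)$. This proves Theorem \ref{t2}.

\begin{thebibliography}{99}\small
\bibitem{Ba} T.H. Baker, Vertex operator realization of symplectic and orthogonal $S$-functions, J. Phys. A 29 (1996).
\bibitem{BJL} W. Balser, W.B. Jurkat and D.A. Lutz, Birkhoff invariants and Stokes' multipliers for meromorphic linear differential equations, J. Math. Anal. Appl. 71 (1979).
\bibitem{CMP} P.-E. Chaput, L. Manivel and N. Perrin, Quantum cohomology of minuscule homogeneous spaces III, Canad. J. Math. 62 (2010).
\bibitem{Ch25} C.H. Chow, Gamma conjecture I for flag varieties, preprint (2025).
\bibitem{CDG} G. Cotti, B. Dubrovin and D. Guzzetti, Helix structures in quantum cohomology of Fano varieties, arXiv:1811.09235.
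\bibitem{CV} G. Cotti and A. Varchenko, On the Satake correspondence for the equivariant quantum differential equations and qKZ difference equations of Grassmannians, arXiv:2409.09657.
\bibitem{Du98} B. Dubrovin, Geometry and analytic theory of Frobenius manifolds, Proc. ICM Berlin, Vol. II (1998).
\bibitem{FZ} B. Fang and P. Zhou, Gamma II for toric varieties from integrals on T-dual branes and homological mirror symmetry, arXiv:1903.05300.
\bibitem{Fon} A. Fonarev, Full exceptional collections on Lagrangian Grassmannians, Int. Math. Res. Not. (2022).
\bibitem{Fo06} P.J. Forrester, Hard and soft edge spacing distributions for random matrix ensembles with orthogonal and symplectic symmetry, Nonlinearity 19 (2006).
\bibitem{FR01} P.J. Forrester and E.M. Rains, Interrelationships between orthogonal, unitary and symplectic matrix ensembles, MSRI Publ. 40 (2001).
\bibitem{GGI} S. Galkin, V. Golyshev and H. Iritani, Gamma classes and quantum cohomology of Fano manifolds: Gamma conjectures, Duke Math. J. 165 (2016).
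\bibitem{GM} V. Golyshev and L. Manivel, Quantum cohomology and the Satake isomorphism, arXiv:1106.3120.
\bibitem{Gu99} D. Guzzetti, Stokes matrices and monodromy of the quantum cohomology of projective spaces, Comm. Math. Phys. 207 (1999).
\bibitem{HK} X. Hu and H.-Z. Ke, Gamma conjecture II for quadrics, Adv. Math. 420 (2023).
\bibitem{KT} A. Kresch and H. Tamvakis, Quantum cohomology of the Lagrangian Grassmannian, J. Algebraic Geom. 12 (2003); Quantum cohomology of orthogonal Grassmannians, Compos. Math. 140 (2004).
\bibitem{KP} A. Kuznetsov and A. Polishchuk, Exceptional collections on isotropic Grassmannians, J. Eur. Math. Soc. 18 (2016).
\bibitem{Lu} Y.L. Luke, The Special Functions and Their Approximations, Vol. I, Academic Press, 1969.
\bibitem{Ma} I.G. Macdonald, Symmetric Functions and Hall Polynomials, 2nd ed., Oxford, 1995.
\bibitem{Mi} L.C. Mihalcea, On equivariant quantum cohomology of homogeneous spaces: Chevalley formulae and algorithms, Duke Math. J. 140 (2007).
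\bibitem{MR} R. Moschetti and M. Rampazzo, Fullness of the Kuznetsov--Polishchuk exceptional collection for the spinor tenfold, Algebr. Represent. Theory 27 (2024).
\bibitem{PR} C. Pech and K. Rietsch, A Landau--Ginzburg model for Lagrangian Grassmannians, Langlands duality and relations in quantum cohomology, arXiv:1304.4958.
\bibitem{SvK} A. Samokhin and W. van der Kallen, Highest weight category structures on ${\rm rep}(B)$ and full exceptional collections on generalized flag varieties over $\mathbb Z$, preprint (2024).
\bibitem{Ue05} K. Ueda, Stokes matrices for the quantum cohomologies of Grassmannians, Int. Math. Res. Not. (2005).
\end{thebibliography}

\end{document}
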